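\documentclass[12pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[british]{babel}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{dfn*}{Definition}
\newtheorem*{notation*}{Notation}
\newtheorem*{rmk*}{Remark}
\newtheorem*{qn*}{Question}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{C}P}
\DeclareMathOperator{\sign}{sign}

\title{Seifert Fibred L-Spaces Bounding Rational Homology 4-Balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which Seifert fibred L-spaces over $S^2$ bound smooth rational homology 4-balls, apart from an explicit list of manifolds with four singular fibres. Outside this list, correction terms and Casson--Gordon invariants together form a complete obstruction, which vanishes exactly when the plumbing lattice has a cubiquitous embedding with small column sums. This settles Casson's problem for all such L-spaces with three singular fibres, and for all positive rational surgeries on positive torus knots.
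\end{abstract}

\tableofcontents

\section{Introduction}

\begin{dfn*}
Let $b$ be an integer and let $\gamma_1,\dots,\gamma_L>1$ be rational. Put $\beta_i=1/\gamma_i$ and suppose that $b>\sum\beta_i$. Expand each $\gamma_i$ as a negative continued fraction $[m_1,\dots,m_s]^-=m_1-1/(m_2-\cdots)$ with all $m_j\geq2$. Let $\Gamma$ be the star-shaped graph with central framing $-b$ whose $i$th leg has framings $-m_1,\dots,-m_s$, read from the centre outwards. We write $Y(b;\gamma_1,\dots,\gamma_L)$ for the boundary of the negative definite plumbing $P$ on $\Gamma$. Two legs are \textbf{complementary} if $\beta_i+\beta_j=1$.
\end{dfn*}

Casson asked which rational homology 3-spheres bound smooth rational homology 4-balls \cite[Problem 4.5]{kirby}. The manifolds just defined are, up to orientation, all the rational homology spheres that are Seifert fibred over $S^2$, and they have been the main testing ground for this question since \cite{cassonharer}.

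Lisca answered it for lens spaces and their connected sums \cite{lisca1,lisca2}. For three singular fibres there are answers for double branched covers of odd pretzel knots \cite{greenejabuka}, for certain further Montesinos families \cite{lecuona1}, for graphs with complementary legs \cite{lecuona2}, and for spherical manifolds \cite{choepark}. Aceto, Golla, Larson and Lecuona treated positive integral surgeries on positive torus knots \cite{acetogolla,AGLL}, and pointed out the lack of a strategy for general three-legged lattices. Lokteva studied large integral surgeries on a class of iterated torus knots \cite{lokteva1}. She then constructed many three-legged examples and raised the problem of classifying the positive \emph{rational} surgeries on torus knots that bound \cite{lokteva2}. The analogous problem for smoothings of weighted homogeneous singularities was solved by Stipsicz, Szab\'o and Wahl and by Bhupal and Stipsicz \cite{SSW,BS}.

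The smooth results above all begin with Donaldson's theorem, which gives a lattice embedding whenever there is a rational homology ball. Our aim is to say which embeddings guarantee a ball. We reverse the sign of the intersection form throughout. Thus $\Lambda$ is the positive definite lattice on the $n$ vertices of $\Gamma$, adjacent vertices have product $-1$, and the \textbf{weight} of a vertex $v$ is $|v|^2$.

\begin{dfn*}
An \textbf{embedding} is an isometric inclusion $\Lambda\subset\Z^n$ of the same rank. We view it as a square matrix whose rows are the vertices. It is \textbf{cubiquitous} \cite{greeneowens} if every class in $\Z^n/\Lambda$ meets $\{0,1\}^n$. It is \textbf{balanced} if every column has sum $0$ or $\pm1$, except that one column may have sum $\pm2$.
\end{dfn*}

\begin{dfn*}
The \textbf{special triples} $(\gamma_1,\gamma_2,\gamma_3)$ of \textbf{order} $k$ are the permutations of the following:
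\begin{align*}
k=3:\quad&(3,3,3);\\
k=2:\quad&(2,4,4);\\
k=1:\quad&\Big(2,\frac{4g}{g-1},\frac{4g}{g+1}\Big)\ \text{for odd }g\geq3,\qquad \Big(4,\frac83,\frac83\Big),\\
&\Big(3,\frac{3g}{g-1},\frac{3g}{g+1}\Big)\ \text{for }g\geq4\text{ prime to }3.
\end{align*}
For a special triple and $q\geq1$ we put
\begin{align*}
Y_0&=Y(k+1;\gamma_1,\gamma_2,\gamma_3),\\
Y_q&=Y\big(2;\gamma_1,\gamma_2,[2^{[q-1]},k+1,\gamma_3+q]^-\big),\\
Z_q&=Y\big(3;\gamma_1,\gamma_2,\gamma_3,[2^{[q-1]},k+1,q+1]^-\big),
\end{align*}
where $2^{[q-1]}$ stands for $q-1$ twos. We call $Z_q$ \textbf{exceptional} if some $\gamma_i$ is not an integer.
\end{dfn*}

\begin{thm}\label{main}
Let $Y=Y(b;\gamma_1,\dots,\gamma_L)$ have $L\geq3$, $b\geq L-1$ and no complementary legs. Consider the following statements.
\begin{enumerate}
\item[(1)] $Y$ bounds a smooth rational homology 4-ball.
\item[(2)] There are a metaboliser $H\subset H^2(Y)$ of the linking form and a spin$^c$ structure $\mathfrak s$ with two properties. The correction term $d(Y,\mathfrak s+h)$ vanishes for all $h\in H$. The Casson--Gordon invariant $\sigma(Y,\chi_h)$ is $\pm1$ for all $h\in H$ whose character $\chi_h$ is non-trivial on the regular fibre.
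\item[(3)] $\Lambda$ has a balanced cubiquitous embedding.
\end{enumerate}
Then $(1)\Rightarrow(2)\Rightarrow(3)$. Unless $Y$ is an exceptional $Z_q$, and in particular whenever $L\neq4$, the three statements are equivalent.
\end{thm}

\begin{rmk*}
If $Y$ is an L-space, then $\Gamma$ is the graph of a rational singularity \cite{nemethi}, and so $b\geq L-1$. Deleting two complementary legs and lowering $b$ by one preserves both this inequality and the rational homology cobordism class \cite{lecuona2}, \cite[Lemma 6.2]{acetogolla}. Hence Theorem \ref{main} and \cite{lisca1} cover every Seifert fibred L-space over $S^2$ that does not reduce to an exceptional $Z_q$. Condition (3) is a finite check.
\end{rmk*}

\begin{cor}\label{torus}
For every positive torus knot $K$ and every rational $r>0$, Theorem \ref{main} and Lisca's theorems decide whether $S^3_r(K)$ bounds a rational homology 4-ball. The same holds for $(p_2\alpha_2\pm1)$-surgery on any positive iterated torus knot $T(p_1,\alpha_1;p_2,\alpha_2)$.
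\end{cor}

The proof gives more than the criterion. If $Y$ as in Theorem \ref{main} bounds, then either it is some $Y_q$ or $Z_q$, or it has an embedding in which all but at most two columns have non-zero entries $(1,-1)$ or $(1,1,-1)$, up to sign. In the second case the ball can be read off from the matrix. For example, $-S^3_{49}(T(3,17))=Y(2;2,\frac32,\frac{17}6)$ has the embedding
\[
\begin{pmatrix}
1&-1&0&0&0&0\\ 0&1&-1&0&0&0\\ 0&0&1&-1&0&0\\ 0&0&0&1&-1&0\\ -1&-1&0&0&0&1\\ 1&1&1&1&1&1
\end{pmatrix}
\]
with column sums $1,0,1,1,0,2$. The two sporadic surgeries of \cite{acetogolla,AGLL}, $S^3_{64}(T(3,22))$ and $S^3_{256}(T(6,43))$, are $Y_2$ for the triple $(2,3,6)$ and $Y_5$ for the triple $(2,6,3)$.

Two ideas replace the usual case analysis of embeddings. The first is that a single well-chosen Casson--Gordon invariant measures all the column sums at once. The second is to represent each column by an arrangement of curves in $\overline{\CP^2}$ and to cancel the unwanted intersections.

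Several ingredients come from elsewhere. The instanton bound on Casson--Gordon invariants goes back to Fintushel and Stern, Mati\'c and Ruberman \cite{FS,matic,ruberman}. The cubiquity obstruction is due to Greene and Jabuka \cite{greenejabuka}. The vector of column sums is the Wu element, which has been used to obstruct cubiquity \cite{choietal}. Embeddings serve as a guide to constructions in \cite{lokteva2}. For integral special triples, the manifolds $Y_q$ and $Z_q$ are those found in \cite{SSW,BS}.

We prove nothing about toroidal surgeries on iterated torus knots beyond the sufficient condition of Theorem \ref{gluing}, nor about Seifert spaces with $b<L-1$. Within the range of Theorem \ref{main} we leave one question open.

\begin{qn*}
Which exceptional $Z_q$ bound rational homology 4-balls?
\end{qn*}

\subsection{Outline of Paper}
Section \ref{prelim} contains three lemmas about legs. In Section \ref{CGsec} we show that embeddings coming from balls are balanced, outside one degenerate situation. In Section \ref{gluesec} we build a ball from any balanced embedding that avoids three small patterns, called poles. Section \ref{polesec} uses cubiquity to classify the graphs with a pole, which include the degenerate ones. Section \ref{existsec} supplies the remaining balls and finishes the proofs.

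\section{Preliminaries on Lattice Embeddings}\label{prelim}

\begin{notation*}
For $z\in\Lambda\otimes\R$, let $z[v]$ be the coefficient of the vertex $v$, so that $z=\sum z[v]\,v$. For a set $S$ of vertices, $v_S$ is their sum and $\partial S$ is the set of edges $vw$ with $v\in S$ and $w\notin S$. The sum of all the vertices is $W$. Under an embedding, its coordinates $w_j$ are the column sums. A vector in $\Z^n$ is \textbf{odd} if all its entries are odd. We write $\{t\}$ for the fractional part of $t$.
\end{notation*}

An embedding is cubiquitous exactly when every odd vector is congruent modulo $2\Lambda$ to a vector in $\{\pm1\}^n$. In any tree we have
\begin{equation}\label{flux}
z\cdot v_S=\sum_{v\in S}(|v|^2-\deg v)\,z[v]+\sum_{vw\in\partial S}(z[v]-z[w]),
\qquad W\cdot v_S=|v_S|^2-|\partial S|.
\end{equation}

Let $A$ be the lattice of a leg, considered on its own, with first vertex $a$ and determinant $\alpha$. Let $a^\vee\in A^*$ have product $1$ with $a$ and product $0$ with the other vertices of $A$. Then $|a^\vee|^2=\beta$, a reduced fraction with denominator $\alpha$. All coefficients of $a^\vee$ are positive, and $a^\vee$ generates $A^*/A$. The next two lemmas are close to the embedding inequality of Issa and McCoy \cite{issamccoy}.

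\begin{lem}\label{leg}
Every $u\in A^*$ other than $0$ and $a^\vee$ satisfies $|u|^2>u\cdot a^\vee$.
\end{lem}

\begin{proof}
Suppose that $|u|^2\leq u\cdot a^\vee=u[a]$. This is unchanged if $u$ is replaced by $a^\vee-u$, so we may assume $u\cdot a\leq0$. For $t\geq0$ let $S^\pm_t=\{v:\pm u[v]>t\}$. Then $u=\int_0^\infty(v_{S_t^+}-v_{S_t^-})\,dt$. By \eqref{flux}, the integer $\pm u\cdot v_{S^\pm_t}$ is positive whenever $S_t^\pm$ is non-empty. Hence $|u|^2\geq\max_v u[v]$. It follows that $u[a]$ is positive and is the largest coefficient of $u$. But then $u\cdot a>0$, a contradiction.
\end{proof}

Now let $c$ be the centre of a star with legs $A_i$ and first vertices $a_i$. The vector $\hat c=c+\sum a_i^\vee$ is orthogonal to the legs, and $|\hat c|^2=b-\sum\beta_i$. In the next lemma we allow $\hat c=0$.

\begin{lem}\label{centre}
Suppose that a star, with all leg weights at least $2$, is realised by vectors in some $\Z^r$. Let $f\in\Z^r$ be a unit vector with $f\cdot c\geq1$. Then $f\cdot\hat c\geq0$. If $f\cdot\hat c=0$, then $f\cdot c=1$ and $f=-\sum_{i\in T}a_i^\vee$ for a set $T$ of legs with $\sum_{i\in T}\beta_i=1$. Different such $f$ give disjoint sets $T$.
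\end{lem}

\begin{proof}
Write $f=f_0+\sum f_i$, where $f_i\in A_i^*$ and $f_0$ is orthogonal to the legs. Then
\[
0\geq f\cdot(f-c)=|f_0|^2-f\cdot\hat c+\sum_i\big(|f_i|^2+f_i\cdot a_i^\vee\big).
\]
Apply Lemma \ref{leg} to each $-f_i$. Disjointness holds because different $f$ are orthogonal.
\end{proof}

The difference formula below is the lattice form of a known recursion for correction terms of lens spaces \cite{leelipshitz}. We also need to locate the minimisers.

\begin{lem}\label{saw}
Let $\kappa\in A^*$ be characteristic. Put $\theta=(\kappa[a]+\beta+1)/2$ and, for $l\in\Z$,
\[ m(l)=\min_{\mu\in A}|\kappa+2la^\vee-2\mu|^2. \]
Then $\theta$ is an odd multiple of $1/2\alpha$, and
\[ m(l+1)-m(l)=8\big(\{\theta+l\beta\}-\tfrac12\big). \]
If $\mu$ attains $m(l')$, then $\mu[a]\leq\lfloor\theta+l\beta\rfloor$ when $l'\leq l$, and $\mu[a]\geq\lfloor\theta+l\beta\rfloor$ when $l'>l$.
\end{lem}

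\begin{proof}
Let $s=\alpha\beta$. As $\alpha a^\vee\in A$ has square $\alpha s$, we have $2\alpha\theta\equiv\alpha s+s+\alpha\equiv1\pmod2$.

Choose $\mu_l\in A$ so that all coefficients of $\eta=\kappa+(2l+1)a^\vee-2\mu_l$ lie in $(-1,1]$. Then $\mu_l[a]=\lfloor\theta+l\beta\rfloor$ and $\eta[a]=2\{\theta+l\beta\}-1$. Let $S$ be an interval in the leg. By \eqref{flux}, $|\eta\cdot v_S|\leq|v_S|^2+|\partial S|$, and the inequality is strict if $\partial S\neq\emptyset$. If $a\notin S$, then $|\partial S|\leq2$ and $\eta\cdot v_S\equiv|v_S|^2\pmod 2$. If $a\in S$, then $|\partial S|\leq1$ and $\eta\cdot v_S\equiv|v_S|^2+1\pmod 2$. In both cases
\[ |(\eta\pm a^\vee)\cdot v_S|\leq|v_S|^2. \]
Splitting $\lambda\in A$ into the components of its level sets writes it as a sum of vectors $\pm v_S$ with pairwise non-negative products (compare \cite{conwaysloane}). So $(\eta\pm a^\vee)\cdot\lambda\leq|\lambda|^2$ for all $\lambda\in A$. Thus $\mu_l$ attains both $m(l)$ and $m(l+1)$, and the difference of these is $4\eta[a]$.

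Finally, $|\kappa+2la^\vee-2\mu|^2$ equals $|\kappa-2\mu|^2-8l\mu[a]$ plus a function of $l$ alone. So if $l'<l''$, the $a$-coefficient of any minimiser for $l'$ is at most that of any minimiser for $l''$. Comparing with $\mu_l$ gives the last claim.
\end{proof}

\section{Casson--Gordon Invariants and Column Sums}\label{CGsec}

If $Y=\partial V$ and the character $\chi\colon H_1(Y)\to U(1)$ extends over $V$, then $\sigma(Y,\chi)=\sign_\chi V-\sign V$. In general one uses a filling of several copies of $(Y,\chi)$ and divides by their number \cite{CG}. The following proposition uses the argument of \cite{FS,matic,ruberman}. We include the proof because we cannot make any assumption on the torsion of $H_1(B)$, and must therefore count reducibles with signs.

\begin{prop}\label{gauge}
Let $B$ be a smooth rational homology 4-ball with boundary $Y$. If $\chi\colon H_1(B)\to U(1)$ satisfies $H^*(Y;\C_\chi)=0$, then $\sigma(Y,\chi)=\pm1$.
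\end{prop}

\begin{proof}
Write $\sigma=\sign_\chi B$, and let $b_i^\chi$ and $b_+^\chi$ be the twisted Betti numbers. The twisted intersection form is non-degenerate, $b_0^\chi=0$, and $b_1^\chi=b_3^\chi$. The Euler characteristic then gives
\[ D:=b_1^\chi-b_+^\chi=-(1+\sigma)/2. \]
So $\sigma$ is odd. Since we may reverse the orientation, it suffices to rule out $D\geq1$.

Attach a cylindrical end to $B$, and consider the flat $U(2)$-bundle $\C_\chi\oplus\C$. Its restriction to $Y$ is non-degenerate, since $H^1(Y;\R\oplus\C_\chi)=0$. Its stabiliser among gauge transformations of determinant one is $U(1)$. Take the connections with the same determinant that differ from the flat one by a form in a Sobolev space with a small exponential weight. Divide by the determinant one gauge transformations tending to the identity. (See \cite[Chapters 3 and 4]{donaldsonbook} for the analysis.) The result is a connected Hilbert manifold with an action of $S^1=U(1)/\{\pm1\}$. The action fixes the reducible connections and is free elsewhere.

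The self-dual curvature is an equivariant Fredholm section. The summand $\R$ of the adjoint bundle contributes neither kernel nor cokernel at a reducible, because $B$ is a rational homology ball. So the index is $2D$. The Chern--Weil integral is zero, so every zero of the section is flat. The zero set is therefore compact, being closed in a space of representations of $\pi_1(B)$ in $U(2)$. Its fixed points have the form $\C_{\chi\psi}\oplus\C_{\psi^{-1}}$, with $\psi$ trivial on $Y$. They are finite in number, and there is at least one.

Make a small equivariant perturbation in a neighbourhood of this compact zero set. Near each fixed zero, a complex linear map of finite rank in the normal directions achieves transversality, since $D\geq0$. Elsewhere the action is free and a generic perturbation does so. We obtain a closed $2D$-manifold with a semifree circle action, modelled near each fixed point on scalar multiplication in $\C^D$.

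This manifold is orientable, and the orientations of the local models all agree. Indeed, glue on $-B$ with the fixed connection $\C_\chi\oplus\C$. Excision reduces both statements to the closed double of $B$. There Donaldson proves that the determinant line is orientable, and that the orientations given by two splittings $\lambda_0\oplus\lambda_0'\cong\lambda_1\oplus\lambda_1'$ differ by $(-1)^{(c_1(\lambda_0)-c_1(\lambda_1))^2}$ \cite[Section 3]{donaldson}. In our case these classes are torsion, so the sign is $+1$.

Remove balls around the fixed points and divide by $S^1$. This gives a compact oriented manifold with a circle bundle, bounded by copies of $\CP^{D-1}$. The class $c_1^{D-1}$ takes the same non-zero value on every copy, which is impossible.
\end{proof}

For $z\in\Lambda^*$, let $\chi_z$ be the character sending the meridian of $v$ to $e^{2\pi iz[v]}$. It is the character of the class of $z$ in $\Lambda^*/\Lambda=H^2(Y)$. The meridian of $c$ is the regular fibre.

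\begin{dfn*}
An embedding is \textbf{unobstructed} if it is cubiquitous and $\sigma(Y,\chi_z)=\pm1$ for all $z\in\Z^n$ with $z[c]\notin\Z$.
\end{dfn*}

\begin{prop}\label{dictionary}
If $Y$ bounds a rational homology ball $B$, then $P\subset P\cup-B$ induces an unobstructed embedding. Statement (2) of Theorem \ref{main} is equivalent to the existence of an unobstructed embedding.
\end{prop}

\begin{proof}
Spin$^c$ structures on $Y$ correspond to characteristic vectors $\kappa\in\Lambda^*$ modulo $2\Lambda$. Since $\Gamma$ has at most one vertex with $|v|^2<\deg v$, we have $4d=n-\min|\kappa|^2$, the minimum being over the class \cite[Corollary 1.5]{OSplumbed}.

If $Y=\partial B$, then $H^2(P\cup-B)$ modulo torsion is $\Z^n$ \cite{donaldson}. Odd vectors give spin$^c$ structures that extend over $B$, and these have $d=0$ \cite{OSgraded}. This is cubiquity. For $z\in\Z^n$ the character $\chi_z$ extends over $B$. If $z[c]\notin\Z$, then the orbit of the circle action on $Y$ has non-trivial holonomy, so $H^*(Y;\C_{\chi_z})=0$ and Proposition \ref{gauge} applies.

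An unobstructed embedding gives (2) with $H=\Z^n/\Lambda$. For the converse we argue as in \cite{greenenote}. The preimage $U\subset\Lambda^*$ of $H$ is a unimodular lattice. If $\kappa$ represents $\mathfrak s$, then all vectors of $\kappa+2U$ have square congruent to $n$ modulo $8$, and the least square is $n$. So these are the characteristic vectors of $U$, and $U\cong\Z^n$ by Elkies' theorem \cite{elkies}. This embedding is unobstructed.
\end{proof}

\begin{lem}\label{formula}
If $z\in\Lambda^*$ has all coefficients in $[0,1]$ and $0<z[c]<1$, then $\sigma(Y,\chi_z)=1-2\,z\cdot(W-z)$.
\end{lem}

\begin{proof}
Let $N$ be the order of $\chi_z$. Regard $P$ as an orbifold with isotropy $\Z/N$ along each sphere and $(\Z/N)^2$ at each double point. Then $\chi_z$ defines a flat orbifold line bundle on $P$.

Suppose that $z[v]$ is an integer. Then $v$ has two neighbours, whose coefficients are not integers and add up to $1$. Otherwise the integrality of the products of $z$ with the vertices would propagate down the leg and give $z[c]\in\Z$. It follows that the twisted cohomology of $P$ vanishes: on each sphere either the isotropy acts non-trivially, or what remains is an annulus with non-trivial holonomy.

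Apply the orbifold signature theorem \cite{kawasaki}, with and without twisting, to copies of $P$ closed up by a filling. Its singular terms are those of the $G$-signature theorem. They are evaluated, for $x\in[0,1]\cap\frac1N\Z$, by
\[
\frac1{N^2}\sum_{j=1}^{N-1}\frac{e^{2\pi ijx}-1}{\sin^2(\pi j/N)}=-2x(1-x),\qquad
\frac iN\sum_{j=1}^{N-1}e^{2\pi ijx}\cot\frac{\pi j}N=s(x),
\]
where $s(x)=2x-1$ for $0<x<1$ and $s(0)=s(1)=0$. We get
\[
\sigma(Y,\chi_z)=n-2\sum_v|v|^2z[v](1-z[v])-\sum_{\text{edges }uv}s(z[u])\,s(z[v]).
\]
By the previous paragraph, the last sum is unchanged if we put $s(x)=2x-1$ at $0$ and $1$ too. Now use $(2x-1)(2x'-1)=1-2x(1-x')-2x'(1-x)$ on each of the $n-1$ edges.
\end{proof}

The maximum of $z\cdot(W-z)$ over $z\in\Z^n$ is
\[ \omega=\sum_j\lfloor w_j^2/4\rfloor, \]
and the embedding is balanced if and only if $\omega\leq1$. We show that the maximum is attained at a point where Lemma \ref{formula} applies.

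\begin{prop}\label{balanced}
Let $\Gamma$ be as in Theorem \ref{main}. An unobstructed embedding is balanced, unless $L=3$, $b=2$, $\sum\beta_i=1$, and some column consists of a single entry $\pm1$ in row $c$.
\end{prop}

\begin{proof}
Assume that $\omega\geq1$ and that we are not in the excluded situation. Let $\mathcal M$ be the finite set of shortest vectors in $W+2\Z^n$. These have entry $\pm1$ where $w_j$ is odd and $0$ elsewhere. We have $\mathcal M=-\mathcal M$ and $W\notin\mathcal M$. The maximisers are the vectors $(W-y)/2$ with $y\in\mathcal M$. We use the following move:
\begin{equation}\label{move}
\begin{gathered}
\text{if $y\in\mathcal M$, $S$ is an interval in a leg and $(y-W)\cdot v_S>0$,}\\
\text{then $y-2v_S\in\mathcal M$.}
\end{gathered}
\end{equation}
Indeed, $(y-W)\cdot v_S$ is even and $|\partial S|\leq2$, so $y\cdot v_S\geq|v_S|^2$ by \eqref{flux}. The move does not change $y[c]$.

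Call a unit vector $f$ with $f\cdot c\geq1$ \emph{split} if $f[c]=0$. Let there be $s$ split vectors. By Lemma \ref{centre} they correspond to disjoint sets $T$ of legs, each of size at least $3$ as there are no complementary legs. Let $R$ be the set of remaining legs, and put
\[ c'=c-\sum_{f\text{ split}}f=\hat c-\sum_{i\in R}a_i^\vee. \]
Then $c'$ is a positive integer combination of the non-split $f$. These all have $f[c]>0$, and $c'[c]=1$. So they all have $f[c]<1$, unless $c'$ is itself a unit vector. In that case $b=s+1$ and $3s\leq L\leq s+2$. This forces $s=1$, $L=3$, $b=2$ and $c'=\hat c$, which is the excluded situation.

Choose $y\in\mathcal M$ with $|y[c]|$ minimal, and suppose that $y[c]\geq1$. Apply \eqref{move} to single vertices for as long as possible. Then $u=y-W$ has $u\cdot v\leq0$ for every leg vertex $v$, and $u\cdot\hat c\geq0$. Hence $u\cdot c'\geq0$. If $s\geq1$, then
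\[ y\cdot c'\geq W\cdot c'=b-L+\sum_T(|T|-1)\geq1. \]
If $s=0$, then $u\cdot c$ is positive, because $u\neq0$. It is also even, so $y\cdot c'=y\cdot c\geq b-L+2\geq1$. In both cases some non-split $f$ has $y\cdot f=1$. Then $y-2f\in\mathcal M$ contradicts minimality, since $0<f[c]<1$. By symmetry, $|y[c]|<1$.

Among the elements of $\mathcal M$ with this value of $y[c]$, choose one minimising $\sum y[v]^2$. A component $S$ of $\{v:y[v]>1\}$ would have $(y-W)\cdot v_S>0$ by \eqref{flux}, and \eqref{move} would lower the sum. The same applies to $-y$. So $|y[v]|\leq1$ for all $v$. Lemma \ref{formula}, applied to $z=(W-y)/2$, gives $1-2\omega=\pm1$.
\end{proof}

\section{Rational Homology Balls from Lattice Embeddings}\label{gluesec}

In this section $\Gamma$ is any tree whose lattice $\Lambda$ is positive definite. We fix the signs of the basis vectors so that all $w_j\geq0$.

\begin{notation*}
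We write $(u,v;w)$ for a column with entries $1$ in rows $u$ and $v$, entry $-1$ in row $w$, and zeros elsewhere, and similarly for other numbers of entries. The \textbf{type} of a column is the list of its non-zero entries. A \textbf{triangle} is a column of type $(1,1,-1)$.
\end{notation*}

\begin{dfn*}
A \textbf{pole of order $k$} at a vertex $x$ is a set of columns of the following form:
\begin{align*}
k=1:\quad&(x;\,);\\
k=2:\quad&(u_1,u_2,u_3;u_0),\ (u_1,u_2;u_3),\ (u_1,x;u_2),\ (u_2,x;u_1);\\
k=3:\quad&(u_1,u_2,u_3;u_0),\ (u_1,x;u_2),\ (u_2,x;u_3),\ (u_3,x;u_1).
\end{align*}
Here $x$ may equal $u_0$, and for $k=2$ it may equal $u_3$.
\end{dfn*}

\begin{thm}\label{gluing}
If a definite tree has a balanced embedding with no pole, then the boundary of its plumbing bounds a smooth rational homology 4-ball.
\end{thm}

\begin{proof}
\emph{Step 1: the columns.} Let $N_j$ be the sum of the squares of the entries in column $j$, and put $\epsilon_j=(N_j-w_j^2)/2-1$. Since $\sum|v|^2-|W|^2=2(n-1)$, we have $\sum\epsilon_j=-1$.

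No column is zero or of type $(1)$. So a column with $w_j\leq1$ has $\epsilon_j\geq0$. It has $\epsilon_j=0$ exactly for the types $(1,-1)$ and $(1,1,-1)$. It has $\epsilon_j=1$ exactly for the types
\begin{equation}\label{types}
(2,-1),\qquad(1,1,-1,-1),\qquad(1,1,1,-1,-1).
\end{equation}
Hence there is a column with $w_j=2$ and $\epsilon_j<0$. Apart from columns with $\epsilon_j=0$, the matrix therefore consists either of one column of type $(2)$ or $(1,1,1,-1)$, or of one column of type $(1,1)$ and one of a type in \eqref{types}.

For each column $j$ take a copy of $\overline{\CP^2}$. For each vertex $v$ with entry $v_j\neq0$, place in it a line or a smooth conic, oriented to represent $v_j$ times the generator. Put these spheres in general position. The spheres of $u$ and $v$ meet in $|u_jv_j|$ points, which we call \emph{$uv$-crossings}. They are positive if $u_jv_j<0$ and negative if $u_jv_j>0$.

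The signed number of all $uv$-crossings is $1$ if $u$ and $v$ are adjacent, and $0$ otherwise. So we can pair every negative $uv$-crossing with its own positive $uv$-crossing, necessarily in another column. Fix such a pairing. The unpaired crossings correspond to the edges of $\Gamma$.

\emph{Step 2: the type $(1,1,1,-1,-1)$ does not occur.} Suppose that it does. Add to $\Gamma$ an extra edge for each of its four negative crossings, and one for the negative crossing of the column of type $(1,1)$. Assign to a positive $uv$-crossing a walk from $u$ to $v$, as follows. If the crossing is unpaired, or is paired with one of these five, take the corresponding edge. If it is paired with the negative crossing of a triangle $(u,v;w)$, concatenate the walks of the two positive crossings of that triangle.

Start from the six positive crossings of our column. A triangle has only one negative crossing, so none is reached twice. Thus the recursion ends, and no edge is used twice in the six walks. Each walk contains a segment that joins two of the five vertices of the column, with entries of opposite signs, and meets none of the five in between. These segments avoid the first four extra edges, so at least five of them lie in $\Gamma$. But five edge-disjoint trails, each joining two of five given vertices, contain a cycle. This is a contradiction.

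\emph{Step 3: independence of cycles.} Let $G$ be the graph whose nodes are the columns and whose edges are the pairs of crossings. For a vertex $v$ of $\Gamma$, let $G_v\subset G$ consist of the columns with $v_j\neq0$ and the pairs involving $v$. We claim that
\begin{equation}\label{inj}
\bigoplus_vH_1(G_v;\Q)\longrightarrow H_1(G;\Q)
\end{equation}
is injective.

Let $(\zeta_v)$ be a non-zero element of the kernel. A pair of $uv$-crossings lies only in $G_u$ and $G_v$, so it has opposite coefficients in $\zeta_u$ and $\zeta_v$. Call its two crossings \emph{active} if these coefficients are non-zero. Since $\zeta_v$ is a cycle, no vertex $v$ is involved in exactly one active crossing of a column.

Define the \emph{surplus} of a column as the number of its active positive crossings minus the number of its active negative ones. The surpluses add up to zero, and at least two columns have active crossings. For a column with active crossings the possibilities are these.
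\begin{itemize}
\item A triangle has all three crossings active, and surplus $1$.
\item A column of type $(2,-1)$ has surplus $2$.
\item In a column with four entries, the active crossings form a 3-cycle, a 4-cycle, or the complete graph with at most one edge removed. For type $(1,1,-1,-1)$ the surplus is then non-negative. For type $(1,1,1,-1)$ it is negative in just two cases: it is $-3$ if exactly the three negative crossings are active, and $-1$ if two positive ones are active as well.
\end{itemize}
At most one active column is not a triangle. So there is a column $(u_1,u_2,u_3;u_0)$ of negative surplus. Surplus $-1$ is impossible, as five crossings would be paired with those of a single triangle. Hence there are exactly three active triangles. Three of their positive crossings are paired with the negative crossings $u_1u_2$, $u_2u_3$, $u_3u_1$ of this column. Their other six crossings are paired among themselves.

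Suppose that one triangle receives two of these negative crossings. After renumbering, it is $(u_1,u_2;u_3)$. There remain two negative $u_1u_2$-crossings, and each of the other triangles receives one. The remaining four crossings of these two triangles are paired with each other. So they are $(u_1,x;u_2)$ and $(u_2,x;u_1)$, and we have a pole of order $2$.

Otherwise the triangles have vertex sets $\{u_i,u_j,x_{ij}\}$, one for each pair $i<j$. If some $x_{ij}=x$ is not among $u_1,u_2,u_3$, then pairing the crossings that involve $x$ forces all three $x_{ij}$ to equal $x$. It also forces each $u_i$ to appear once with each sign, so we have a pole of order $3$. If not, all three triangles have vertex set $\{u_1,u_2,u_3\}$. Each pair $u_iu_j$ is then the negative crossing of exactly one of them, and we have a pole of order $2$ with $x=u_3$. This proves the claim.

\emph{Step 4: the construction.} For each pair of crossings, remove small balls around the two points. The spheres meet the new boundaries in Hopf links of opposite signs. Glue the two boundaries so that these links match. We obtain a closed oriented 4-manifold $X_0$ with $b_2(X_0)=n$ and $H_1(X_0)=H_1(G)$. The spheres of $v$ join up to form an embedded oriented surface $\Sigma_v$, possibly disconnected, of total self-intersection $-|v|^2$. These surfaces meet in one positive point for each edge of $\Gamma$, and nowhere else.

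The surface $\Sigma_v$ consists of spheres joined by tubes according to $G_v$. Choose $b_1(G_v)$ disjoint circles on it, away from the crossings, which cut it into planar pieces and map to a basis of $H_1(G_v)$. By \eqref{inj}, all these circles together are independent in $H_1(X_0;\Q)$. Extend them to a basis by circles disjoint from the surfaces.

Perform surgery on every circle. For a circle on $\Sigma_v$, use a framing that contains its normal direction in $\Sigma_v$, so that the surface is surgered too. This kills $b_1$, preserves $b_2$ and the self-intersections, and turns each $\Sigma_v$ into a disjoint union of spheres. Take the connected sum of the components of the 4-manifold, and tube together the spheres belonging to each $v$.

We now have a closed connected manifold with $b_1=0$ and $b_2=n$ that contains the plumbing on $\Gamma$. By the Mayer--Vietoris sequence, the complement of the plumbing is a rational homology ball.
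\end{proof}

\section{Lattice Embeddings with a Pole}\label{polesec}

In the presence of a pole we have to use cubiquity. We begin with the arithmetic that produces the special triples.

\begin{lem}\label{arith}
Let three legs with $\beta_1+\beta_2+\beta_3=1$ span a sublattice of finite index in $\Z^r$, and suppose that $h=a_1^\vee+a_2^\vee+a_3^\vee\in\Z^r$. The projections of an odd vector to the legs give numbers $\theta_1,\theta_2,\theta_3$ as in Lemma \ref{saw}. Let $O\subset(0,1)^3$ be the set of all resulting triples of fractional parts. Suppose that
\begin{equation}\label{tips}
y\in O\ \text{ and }\ y_1+y_2+y_3=\tfrac12\quad\Longrightarrow\quad y_j<\beta_j\ \text{ for all }j.
\end{equation}
Then $(\gamma_1,\gamma_2,\gamma_3)$ is special of order $1$, and some $y\in O$ has $y_1+y_2+y_3=\frac12$.
\end{lem}

\begin{proof}
The map $z\mapsto(z\cdot a_i^\vee)_i$ identifies $\Z^r/\bigoplus A_i$ with a subgroup $J$ of $(\R/\Z)^3$ of order $\sqrt{\alpha_1\alpha_2\alpha_3}$. It contains $(\beta_1,\beta_2,\beta_3)$, and its elements have coordinate sum $0$. The set $O$ is a coset of $J$ with coordinate sum $\frac12$ modulo $1$. Replacing an odd vector $\kappa$ by $-\kappa-2h$ shows that $O=-O$.

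The kernel of the $i$th projection of $J$ has order $d_i=|J|/\alpha_i$. So $\alpha_1=d_2d_3$, $\alpha_2=d_1d_3$ and $\alpha_3=d_1d_2$. Each $\alpha_i$ divides the least common multiple of the other two, so the three numbers $\gcd(d_i,d_j)$ are equal. Number the legs so that $d_1\geq d_2\geq d_3$, and put
\[ \rho=\frac1{d_1}+\frac1{2\alpha_1}-\frac1{2\alpha_2}-\frac1{2\alpha_3}=\frac1{d_1}+\frac{d_1-d_2-d_3}{2d_1d_2d_3}. \]

Fix $j$, and translate $O$ by $-\beta_j$ in the $j$th coordinate. The $i$th coordinates are still odd multiples of $1/2\alpha_i$. The kernel of the first projection is generated by $(0,1/d_1,-1/d_1)$. So the translate contains a point with a real lift $y'$ such that
\[ y_1'=\frac1{2\alpha_1},\qquad 0<y_2'\leq\frac1{d_1}-\frac1{2\alpha_2},\qquad y_1'+y_2'+y_3'=\frac12-\beta_j. \]
By \eqref{tips}, $y_3'$ is negative, so $y_3'\leq-1/2\alpha_3$. Therefore
\begin{equation}\label{bound}
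\beta_j\geq\tfrac12-\rho\qquad(j=1,2,3).
\end{equation}
The same argument without the translation gives a point of $O$ with sum $\frac12$, provided that $\rho<\frac12$. This inequality will hold in every case that survives.

The $\beta_j$ are not all $\frac13$, since $27$ is not a square. So $\rho>\frac16$, that is,
\[ d_1(d_2d_3-3)<6d_2d_3-3d_2-3d_3. \]
If $d_2+d_3\geq6$, this gives $d_1\leq5$. For $(d_2,d_3)=(4,1)$ it gives $d_1<9$, and for $(3,2)$ it gives $d_1<7$. With the condition on common divisors, the following cases remain for $(d_1,d_2,d_3)$.
\begin{enumerate}
\item $(g,2,1)$ with $g\geq3$ odd. Here $\rho=\frac14+\frac1{4g}$ and $\beta_1=\frac12$. The numbers $\beta_2,\beta_3$ are multiples of $\frac1{2g}$, so by \eqref{bound} they are $\frac{g\pm1}{4g}$.
\item $(g,3,1)$ with $g\geq4$ prime to $3$. Here $\rho=\frac16+\frac1{3g}$. So $\beta_1=\frac13$, and $\beta_2,\beta_3$ are $\frac{g\pm1}{3g}$.
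\item $(d_1,2,2)$ with $d_1$ even. Here $\rho=\frac18+\frac1{2d_1}$ and $\beta_1\in\{\frac14,\frac34\}$. Some $\beta_j$ is at most $\frac14$, so $d_1\leq4$. Three odd multiples of $\frac14$ cannot add up to $1$. So $d_1=4$, and we get $(\frac14,\frac38,\frac38)$.
\item $(5,4,1)$, $(7,4,1)$, $(5,3,2)$ or $(5,4,3)$. Here $\rho\leq\frac15$, so $\frac3{10}\leq\beta_1\leq\frac25$. No reduced fraction with denominator $4$, $6$ or $12$ lies in this range.
\item $(4,4,4)$. This is impossible, as three odd multiples of $\frac1{16}$ cannot add up to $1$.
\item $(d,d,d)$ with $d=3$ or $5$. After renumbering, \eqref{bound} leaves only $(\frac29,\frac29,\frac59)$ and $(\frac8{25},\frac8{25},\frac9{25})$. As $\beta_1=\beta_2$, the difference $y_1-y_2\in d^{-2}\Z$ is constant modulo $1/d$ on $O$. The constant is $0$, because $O=-O$ and $d$ is odd. By counting, every pair of odd multiples of $1/2d^2$ that are congruent modulo $1/d$ occurs as $(y_1,y_2)$. The point with $y_2=\frac1{2d^2}$, $y_1=y_2+\frac{d-1}{2d}$ and $y_3=\frac1{2d}-\frac1{d^2}$ then violates \eqref{tips}.\qedhere
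\end{enumerate}
\end{proof}

\begin{prop}\label{pole}
Let $\Gamma$ be as in Theorem \ref{main}, with a cubiquitous embedding that has a pole of order $k$. Assume either that the embedding is balanced, or that $L=3$ and $k=1$. Then $Y$ is some $Y_q$ or $Z_q$, for a special triple of order $k$.
\end{prop}

\begin{proof}
\emph{Step 1: blowing down.} Let the pole be at $x$, and let $F$ be the sum of the basis vectors of its last $k$ columns. Then $F\cdot x=|F|^2=k$, and $F$ is orthogonal to the other vertices. Put $x'=x-F$, and $v'=v$ for $v\neq x$. The vectors $v'$ realise the graph $\Gamma'$ obtained by lowering the weight of $x$ by $k$. They are linearly dependent, since they lie in $F^\perp$. The columns of $F$ now have sum $0$, and the other columns are unchanged.

If $x$ is in a leg, then as long as that leg contains a vertex of weight $1$, delete this vertex together with its coordinate. This is a blow-down, and it does not affect the other columns. Two adjacent vertices never both have weight $1$: they would be opposite vectors, while some third vertex is adjacent to just one of them. So at each stage the leg has at most one vertex of weight $1$. We end with a linearly dependent star $\Gamma_0$ in some $\Z^r$, with all leg weights at least $2$. Until the end of the proof, $A_i$, $a_i$, $\beta_i$ and $\gamma_i$ refer to $\Gamma_0$, and $c_0=-\sum a_i^\vee$ is its central vector.

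By Lemma \ref{centre}, the legs of $\Gamma_0$ are partitioned into sets $T$ with $\sum_T\beta_i=1$. Each $h_T=\sum_Ta_i^\vee$ is a unit vector whose column has sum $|T|-1$. By our assumption, every $T$ has size $2$ or $3$, and at most one has size $3$. A set of size $2$ must contain what is left of the leg of $x$, since $\Gamma$ has no complementary legs. So there is exactly one set of size $3$, say $\{1,2,3\}$, and we are in one of three cases:
\begin{enumerate}
\item[(A)] $L=3$ and $|c_0|^2=1$;
\item[(B)] $L=4$, the leg of $x$ has disappeared, and $|c_0|^2=1$;
\item[(C)] $L=5$, the legs $A_4$ and $A_5$ are complementary, the leg of $x$ has become $A_5$, and $|c_0|^2=2$.
\end{enumerate}

Reverse the blow-downs. Each new vertex after the first is created next to the previous one, and the last is $x$. Suppose that $x\neq c$, and recall that $b\geq L-1$. In (A) and (C), the first blow-up must then be at an edge $ca$, where $a$ is the first vertex of a leg. In (C), the second must also be at an edge containing $c$. In (B), the first blow-up creates a leaf $a$ next to $c$, and the second must be at the edge $ca$.

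Thus $x$ arises from the edge $ca$ by repeatedly blowing up edges. Label $c$ by $(1,0)$, label $a$ by $(0,1)$, and label each new vertex by the sum of the labels at the ends of its edge. Let $(p,q)$ be the label of $x$. Then $p\geq1$, and $p\geq2$ in case (C). If $x=c$, we are in case (A) with $(p,q)=(1,0)$.

When $p=1$, the graph $\Gamma$ has the shape of $Y_q$ in case (A) and of $Z_q$ in case (B). So we must show that $p=1$ and that $(\gamma_1,\gamma_2,\gamma_3)$ is special of order $k$.

\emph{Step 2: levels.} Let $\kappa\in\Z^n$ be an odd vector with entries $1$ on the coordinates of $F$. Call a family of integers $\lambda=(\lambda_v)$ \emph{good} if $\kappa-2\sum\lambda_vv'\in\{\pm1\}^n$. For each $j\in\Z$, cubiquity gives a $\lambda$ with
\[ \kappa+2jF-2\sum\lambda_vv=\kappa-2\sum\lambda_vv'+2(j-\lambda_x)F\in\{\pm1\}^n. \]
The product of this vector with $F$ is $k(1+2j-2\lambda_x)$. So $\lambda_x\in\{j,j+1\}$, and the entries on $F$ all equal $1+2j-2\lambda_x$. Hence $\lambda$ is good. We have shown:
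\begin{equation}\label{nogap}
\text{the values $\lambda_x$ of good $\lambda$ never miss two consecutive integers.}
\end{equation}

Let $\kappa_0$ be the restriction of $\kappa$ to $\Z^r$, and define the non-negative integers
\[ D(l)=\tfrac18\Big(\min_{\mu\in\bigoplus A_i}|\kappa_0-2lc_0-2\mu|^2-r\Big). \]
If $\lambda$ is good, then $D(\lambda_c)=0$, and the restriction of $\lambda$ to the legs of $\Gamma_0$ attains this minimum. Adding multiples of the linear relation among the $v'$ gives good $\lambda$ with $\lambda_c$ arbitrarily large and arbitrarily small.

Put $y_i(l)=\{\theta_i+l\beta_i\}$, as in Lemma \ref{saw}. Then
\begin{equation}\label{step}
D(l+1)-D(l)=y_1(l)+y_2(l)+y_3(l)-\tfrac32\in\{-1,0,1\}.
\end{equation}
In case (C) this needs a comment. The chain formed by $A_4$, $-h_{\{4,5\}}$ and $A_5$ blows down completely, so $A_4\oplus A_5$ spans a coordinate subspace. Its contribution $y_4(l)+y_5(l)-1$ is therefore an integer in $(-1,1)$, that is, zero. In particular, adding a multiple of $2h_{\{4,5\}}$ to $\kappa$ shifts $\theta_5$ by any chosen multiple of $\beta_5$ and leaves $D$ unchanged.

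\emph{Step 3: gaps.} A \emph{run} is a maximal interval $l_0+1,\dots,l_0+t$ on which $D>0$. We claim that every run has $pt\leq1$.

Call a good $\lambda$ \emph{low} if $\lambda_c\leq l_0$, and \emph{high} otherwise. Say that a vertex $v$ has \emph{gap at least $g$} if $\lambda'_v-\lambda_v\geq g+1$ for every high $\lambda'$ and every low $\lambda$. The centre has gap at least $t$.

The vertex $a$ has gap at least $0$. In case (A), write $a=a_i$. By \eqref{step}, the three numbers $y_j(l_0)$ add up to $\frac52$, and the three numbers $y_j(l_0+t)$ add up to $\frac12$. So $y_i(l_0)>\frac12>y_i(l_0+t)$, and therefore
\begin{equation}\label{wrap}
\lfloor\theta_i+l_0\beta_i\rfloor<\lfloor\theta_i+(l_0+t)\beta_i\rfloor.
\end{equation}
The last part of Lemma \ref{saw} now gives the gap. In case (C), first shift $\theta_5$ so that \eqref{wrap} holds for $i=5$, and argue in the same way. In case (B), the coordinate deleted with $a$ confines $\lambda_a-\lambda_c$ to two consecutive values, so $a$ has gap at least $t-1$.

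Similarly, if $w$ is created by blowing up an edge $uv$, then its coordinate confines $\lambda_w-\lambda_u-\lambda_v$ to two consecutive values. So if $u$ and $v$ have gaps at least $g$ and $g'$, then $w$ has gap at least $g+g'$. By induction $x$ has gap at least $pt$. Now \eqref{nogap} proves the claim.

\emph{Step 4: conclusion.} It remains to identify the triple and to find one $\kappa$ that has a run.

Let $k=1$. Counting ranks shows that $A_1\oplus A_2\oplus A_3$ has finite index in a coordinate sublattice. We may choose the odd vector $\kappa$ freely there. Suppose that $\sum y_j(0)=\frac12$. Then $0$ is the last point of a run, and this run has length $1$ by Step 3. So $\sum y_j(-1)=\frac52$. Thus $y_j(-1)>y_j(0)$, which means that $y_j(0)<\beta_j$, for all $j$. This is \eqref{tips}. By Lemma \ref{arith}, the triple is special of order $1$ and some $\kappa$ has a run.

Let $k=2$ or $3$. The only column with sum $2$ is $(u_1,u_2,u_3;u_0)$, so $u_i=a_i$ for $i=1,2,3$. Take the product of the relation $c_0+\sum a_i^\vee=0$ with the other basis vectors of the pole. For $k=3$ this gives $\beta_1=\beta_2=\beta_3$, so the triple is $(3,3,3)$. For $k=2$ it gives $\beta_1=\beta_2$ and $\beta_3=\beta_1+\beta_2$, so the triple is $(4,4,2)$. With these weights, the $a_i$ have no entries outside the columns of the pole. For $\kappa=(1,\dots,1)$ we then find $y(0)=(\frac56,\frac56,\frac56)$ and $y(0)=(\frac78,\frac78,\frac34)$ respectively. In both cases $D(1)>D(0)$, so there is a run.
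\end{proof}

\section{Existence of the Remaining Rational Homology Balls}\label{existsec}

\begin{prop}\label{exist}
Every $Y_q$, and every $Z_q$ that is not exceptional, bounds a smooth rational homology 4-ball. For $k=1$, the lattice of $Y_0$ has a balanced cubiquitous embedding.
\end{prop}

\begin{proof}
When the triple is integral, these manifolds are links of singularities with rational homology disc smoothings \cite{SSW,BS}. In the notation of \cite{BS}, the $Y_0$ of orders $3$ and $2$ lie in $\mathcal W$ and $\mathcal N$. The other $Y_q$ of these orders form $\mathcal A^3$, $\mathcal B^3_2$ and $\mathcal B^3_4$. The $Z_q$ form $\mathcal A^4$, $\mathcal B^4$ and $\mathcal C^4$. It remains to treat $Y_q$ for $k=1$.

The torus link $T(3,3)$ is a closed chain of three unknots. Let $\delta$ be a small circle around two oppositely oriented strands of its third component, encircling the chain. A full twist along $\delta$, of the appropriate sign, turns $T(3,3)$ into an alternating three-component chain link \cite[Section 5]{neumannreid}. The exterior of that link is the magic manifold $M$. We use the following fillings, computed by Martelli and Petronio \cite[Theorems 1.2 and 1.3]{MP}:
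\begin{itemize}
\item $M(-1,-3+\frac1m)$ and $M(-2,-2+\frac1m)$ are solid tori for every integer $m\neq0$;
\item $M(-1,-2,-5)=S^1\times S^2$;
\item $M(-3,-\frac53,-\frac53)$ is a circle bundle over the Klein bottle.
\end{itemize}
The second item shows that their link, rather than its mirror image, is the one that can be oriented with all linking numbers $+1$. So their conventions are ours. Surgery with coefficients $-1$ and $-2$ on the first two components of $T(3,3)$ turns the third into the right-handed trefoil. By the first item, the twist along $\delta$ unknots it. Because of the signature, the twist must change a positive crossing to a negative one. So it is effected by $(-1)$-surgery on $\delta$.

Attach 2-handles to $D^4$ along $T(3,3)$ with framings $1-|a_i|^2$. Plumb on the rest of the three legs, and attach a $(-1)$-framed 2-handle along $\delta$. The boundary is $M(1-\gamma_1,1-\gamma_2,1-\gamma_3)$, which has $b_1=1$ because $\sum\beta_i=1$. Up to order, the three kinds of special triple give the slopes
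\[
\big(-1,\,-3-\tfrac4{g-1},\,-3+\tfrac4{g+1}\big),\quad
\big(-2,\,-2-\tfrac3{g-1},\,-2+\tfrac3{g+1}\big),\quad
\big(-3,-\tfrac53,-\tfrac53\big).
\]
One of $g\pm1$ is divisible by $4$ in the first case, and by $3$ in the second. So in these cases the boundary is a filling of a solid torus, and hence is $S^1\times S^2$. Cap it off with $S^1\times D^3$. In the third case, cap off with the disc bundle over the Klein bottle. The resulting closed manifold has $b_1=0$, and its $b_2$ is the number of vertices in the three legs.

The cone on $T(3,3)$ and the cores of the handles form spheres $a_1,a_2,a_3$ through a common point. Blow up this point. We get a star of spheres with legs $\gamma_1,\gamma_2,\gamma_3$ and a centre of square $-1$. The handle on $\delta$ gives one more sphere $E$ of square $-1$. It meets $a_3$ in two points of opposite signs, and misses the other spheres.

Now blow up $q$ times, each time at the point where $a_3$ meets the newest exceptional sphere. Let $E'$ be the last exceptional sphere, which is the centre if $q=0$. Following Norman \cite{norman}, tube $E'$ to $E$ along an arc in $a_3$ from the positive point $E'\cap a_3$ to the negative point of $E\cap a_3$. This removes both points. It produces a sphere of square $-2$ that meets $a_3$ once, and meets the other spheres as $E'$ did. We have embedded the plumbing for $Y_q$ in a closed manifold with $b_1=0$ and the same $b_2$. Its complement is a rational homology ball.

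By Proposition \ref{dictionary}, the resulting embeddings are unobstructed. The matrix for $Y_q$ is obtained from that for $Y_0$ by inserting $q$ rows and $q$ triangles, and moving the single entry in the column of $E$. So $\omega$ does not depend on $q$. For large $q$, the graph of $Y_q$ has no complementary legs and has $\sum\beta_i\neq1$. Proposition \ref{balanced} then gives $\omega\leq1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Proposition \ref{dictionary} shows that (1) implies (2), and that (2) gives an unobstructed embedding. By Proposition \ref{balanced} this embedding is balanced, unless $L=3$ and it has a pole of order $1$ at $c$. In that case $Y=Y_0$ by Proposition \ref{pole} and its proof, and Proposition \ref{exist} supplies a balanced cubiquitous embedding. So (2) implies (3).

Assume (3). If the embedding has no pole, then $Y$ bounds by Theorem \ref{gluing}. Otherwise $Y$ is some $Y_q$ or $Z_q$ by Proposition \ref{pole}. By Proposition \ref{exist} it bounds, unless it is an exceptional $Z_q$.
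\end{proof}

\begin{proof}[Proof of Corollary \ref{torus}]
Let $K=T(p,q)$. For $r=pq$ the surgery is a connected sum of two lens spaces, and \cite{lisca2} applies. Otherwise it is Seifert fibred \cite{moser}. It is described by a centre of framing $-1$, two legs with $\beta_1+\beta_2=1-1/pq$, and a third meridian with surgery coefficient $r-pq$.

If $r>pq$, then its negative definite graph has $b=1+\lceil1/(r-pq)\rceil\geq2$. If $0<r<pq$, then the opposite orientation has a negative definite graph with $\beta_1+\beta_2=1+1/pq$, so again $b\geq2$. If there are three legs, no two of them complementary, then Theorem \ref{main} applies. If not, the manifold is rational homology cobordant to an explicit lens space, and \cite{lisca1} applies.

Finally, $(p_2\alpha_2\pm1)$-surgery on the $(p_2,\alpha_2)$-cable of $K$ is surgery on $K$ with coefficient $(p_2\alpha_2\pm1)/p_2^2$ \cite{gordon}.
\end{proof}

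\begin{thebibliography}{99}\small

\bibitem{acetogolla} {\sc Aceto, P., and Golla, M.} Dehn surgeries and rational homology balls. {\em Algebr. Geom. Topol. 17} (2017), 487--527.

\bibitem{AGLL} {\sc Aceto, P., Golla, M., Larson, K., and Lecuona, A.~G.} Surgeries on torus knots, rational balls, and cabling. arXiv:2008.06760.

\bibitem{BS} {\sc Bhupal, M., and Stipsicz, A.~I.} Weighted homogeneous singularities and rational homology disk smoothings. {\em Amer. J. Math. 133} (2011), 1259--1297.

\bibitem{CG} {\sc Casson, A.~J., and Gordon, C.~McA.} On slice knots in dimension three. {\em Proc. Sympos. Pure Math. 32}, Part 2 (1978), 39--53.

\bibitem{cassonharer} {\sc Casson, A.~J., and Harer, J.~L.} Some homology lens spaces which bound rational homology balls. {\em Pacific J. Math. 96} (1981), 23--36.

\bibitem{choepark} {\sc Choe, D.~H., and Park, K.} Spherical 3-manifolds bounding rational homology balls. arXiv:1803.08749.

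\bibitem{choietal} {\sc Choi, E., Saglam, N., Simone, J., Stuopis, K., and Zhou, H.} Cubiquitous lattices and branched covers bounding rational balls. arXiv:2405.00500.

\bibitem{conwaysloane} {\sc Conway, J.~H., and Sloane, N.~J.~A.} Low-dimensional lattices VI. {\em Proc. Roy. Soc. London Ser. A 436} (1992), 55--68.

\bibitem{donaldson} {\sc Donaldson, S.~K.} The orientation of Yang--Mills moduli spaces and 4-manifold topology. {\em J. Differential Geom. 26} (1987), 397--428.

\bibitem{donaldsonbook} {\sc Donaldson, S.~K.} {\em Floer homology groups in Yang--Mills theory}. Cambridge University Press, 2002.

\bibitem{elkies} {\sc Elkies, N.~D.} A characterization of the $\Z^n$ lattice. {\em Math. Res. Lett. 2} (1995), 321--326.

\bibitem{FS} {\sc Fintushel, R., and Stern, R.} Rational homology cobordisms of spherical space forms. {\em Topology 26} (1987), 385--393.

\bibitem{gordon} {\sc Gordon, C.~McA.} Dehn surgery and satellite knots. {\em Trans. Amer. Math. Soc. 275} (1983), 687--708.

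\bibitem{greenenote} {\sc Greene, J.~E.} A note on applications of the $d$-invariant and Donaldson's theorem. {\em J. Knot Theory Ramifications 26} (2017).

\bibitem{greenejabuka} {\sc Greene, J., and Jabuka, S.} The slice-ribbon conjecture for 3-stranded pretzel knots. {\em Amer. J. Math. 133} (2011), 555--580.

\bibitem{greeneowens} {\sc Greene, J.~E., and Owens, B.} Alternating links, rational balls, and cube tilings. Preprint, 2022.

\bibitem{issamccoy} {\sc Issa, A., and McCoy, D.} On Seifert fibered spaces bounding definite manifolds. {\em Pacific J. Math. 304} (2020), 463--480.

\bibitem{kawasaki} {\sc Kawasaki, T.} The index of elliptic operators over $V$-manifolds. {\em Nagoya Math. J. 84} (1981), 135--157.

\bibitem{kirby} {\sc Kirby, R.} Problems in low-dimensional topology. In {\em Geometric topology}, Amer. Math. Soc., 1997, pp.~35--473.

\bibitem{lecuona1} {\sc Lecuona, A.~G.} On the slice-ribbon conjecture for Montesinos knots. {\em Trans. Amer. Math. Soc. 364} (2012), 233--285.

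\bibitem{lecuona2} {\sc Lecuona, A.~G.} Complementary legs and rational balls. arXiv:1701.01980.

\bibitem{leelipshitz} {\sc Lee, D.~A., and Lipshitz, R.} Covering spaces and $\Q$-gradings on Heegaard Floer homology. {\em J. Symplectic Geom. 6} (2008), 33--59.

\bibitem{lisca1} {\sc Lisca, P.} Lens spaces, rational balls and the ribbon conjecture. {\em Geom. Topol. 11} (2007), 429--472.

\bibitem{lisca2} {\sc Lisca, P.} Sums of lens spaces bounding rational balls. {\em Algebr. Geom. Topol. 7} (2007), 2141--2164.

\bibitem{lokteva1} {\sc Lokteva, L.} Surgeries on iterated torus knots bounding rational homology 4-balls. arXiv:2110.05459.

\bibitem{lokteva2} {\sc Lokteva, L.} Constructing rational homology 3-spheres that bound rational homology 4-balls. arXiv:2208.14850.

\bibitem{MP} {\sc Martelli, B., and Petronio, C.} Dehn filling of the ``magic'' 3-manifold. {\em Comm. Anal. Geom. 14} (2006), 969--1026.

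\bibitem{matic} {\sc Mati\'c, G.} $SO(3)$-connections and rational homology cobordisms. {\em J. Differential Geom. 28} (1988), 277--307.

\bibitem{moser} {\sc Moser, L.} Elementary surgery along a torus knot. {\em Pacific J. Math. 38} (1971), 737--745.

\bibitem{nemethi} {\sc N\'emethi, A.} Links of rational singularities, L-spaces and LO fundamental groups. {\em Invent. Math. 210} (2017), 69--83.

\bibitem{neumannreid} {\sc Neumann, W.~D., and Reid, A.~W.} Arithmetic of hyperbolic manifolds. In {\em Topology '90}, de Gruyter, 1992, pp.~273--310.

\bibitem{norman} {\sc Norman, R.~A.} Dehn's lemma for certain 4-manifolds. {\em Invent. Math. 7} (1969), 143--147.

\bibitem{OSgraded} {\sc Ozsv\'ath, P., and Szab\'o, Z.} Absolutely graded Floer homologies and intersection forms for four-manifolds with boundary. {\em Adv. Math. 173} (2003), 179--261.

\bibitem{OSplumbed} {\sc Ozsv\'ath, P., and Szab\'o, Z.} On the Floer homology of plumbed three-manifolds. {\em Geom. Topol. 7} (2003), 185--224.

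\bibitem{ruberman} {\sc Ruberman, D.} Rational homology cobordisms of rational space forms. {\em Topology 27} (1988), 401--414.

\bibitem{SSW} {\sc Stipsicz, A.~I., Szab\'o, Z., and Wahl, J.} Rational blowdowns and smoothings of surface singularities. {\em J. Topol. 1} (2008), 477--517.

\end{thebibliography}
\end{document}
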